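\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cC}{\mathcal C}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Rep}{\operatorname{Rep}}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\tensor}{\otimes}
\newcommand{\jn}{\bowtie}
\newcommand{\eps}{\varepsilon}
\newcommand{\te}{\tilde e}
\newcommand{\tf}{\tilde f}

\begin{document}

\title[Quantum groups or crystals]{Monoidal categories of Lie type are quantum groups or crystals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\mathfrak g$ be a complex simple Lie algebra. We show that every
semisimple monoidal category with the fusion rules of $\mathfrak g$ is, up to
a twist of its associator by scalars, either the representation category of a
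quantum group $U_q(\mathfrak g)$ or the linear span of Kashiwara's category of
crystals. We assume no duals, pivotal structure, braiding, or positivity. A
single $6j$-symbol decides which case occurs. In particular, twisted crystals
are the only non-rigid examples, and the Kazhdan--Wenzl theorem holds in every
Lie type under its original hypothesis of rigidity alone. Parts of the proof resemble
Kuperberg's method of clasps, H-moves, and equinumeration.
\end{abstract}
\maketitle

\section{Introduction}

A basic question about a representation theory is how much of it can be
recovered from its multiplicities. Let $\mathfrak g$ be a complex simple Lie
algebra. By a \emph{categorification} we mean a semisimple $\C$-linear monoidal
category whose simple objects $V_\lambda$ are indexed by the dominant weights
of $\mathfrak g$, have only scalar endomorphisms, and satisfy
$$V_\lambda\tensor V_\mu\cong\bigoplus_\nu N_{\lambda\mu}^\nu V_\nu$$
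with the classical multiplicities. The problem is to find all
categorifications. Equivalently, it is to find all invertible solutions of the
pentagon equation for these fusion rules.

Two kinds of solutions are known. Quantum groups give a family with a parameter
$q$, and crystals give one more solution at $q=0$. The latter is not rigid: no
non-trivial simple object has a dual. The usual approach to classification, by
traces on the endomorphism algebras of a generating object, needs duals from the
start, so it says nothing about solutions of this second kind.

Kuperberg \cite{Ku} described the representation theory of the rank 2 Lie
algebras by webs. The coefficients in his local relations are forced by
consistency. Arbitrary irreducible representations are reached through clasps,
or highest-weight projections, and the strands in a clasp are reordered by
H-moves. Finally, a count shows that the webs are as numerous as the invariants.
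We use his terminology in a category about which only the count is known. Clasps
and H-moves exist in any categorification, and each simple root contributes one
more vertex. Consistency determines the relations among these morphisms up to a
few parameters, and equinumeration shows that they control all other morphisms.
No step requires a dual object.

In this paper, we will prove that the two known kinds of solutions are the only
ones, up to scalar twists (Theorem~\ref{thmain}). This extends the theorem of
Kazhdan and Wenzl \cite{KW}, who classified the rigid categorifications in type
$A$. Their work was continued by Tuba and Wenzl \cite{TW} for braided categories
of orthogonal and symplectic type, by Morrison, Peters, and Snyder \cite{MPS}
for pivotal categories generated by a trivalent vertex, by Copeland and
Edie-Michell \cite{CE} for pivotal categories of type $\mathrm{SO}(4)$, and
recently by Martirosyan and Wenzl \cite{MW} for ribbon categories of type $G_2$.
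Neshveyev and Yamashita \cite{NY2}, working with C$^*$-categories, list the
extension beyond type $A$ as a main open question, and they remark that it is
unclear whether rigidity is automatic. The non-rigid example in rank 1 has been
studied by Etingof and Penneys \cite{EP} and by Alqady and Stroi\'nski
\cite{AS}. As far as we know, the classification without rigidity is new even
for $\mathfrak{sl}(3)$.

\subsection{Acknowledgements}

Several ideas are borrowed. The morphisms $T$ and $\tau_i$ below, and the
construction of Chevalley generators from them, come from Kazhdan and Lusztig
\cite{KL} and Neshveyev and Tuset \cite{NT}. Multiplicity spaces are treated as
weight spaces in the manner of Etingof and Varchenko \cite{EV}. The twisted
quantum groups are essentially those of \cite{NY1}. The induction in
Section~\ref{scrystal} is related to Kashiwara's grand loop \cite{Ka} and to
Joseph's uniqueness theorem for closed families of crystals \cite{Jo}.

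\section{Clasped web spaces and the main theorem}
\label{swebs}

Let $P$ and $Q$ be the weight and root lattices, $\alpha_i$ the simple roots,
$\omega_i$ the fundamental weights, and $\rho=\sum\omega_i$. For $y\in P$, write
$y_i=\langle y,\alpha_i^\vee\rangle$. The letters $\eta,\lambda,\mu,\nu,\zeta$
denote dominant weights, and $\lambda$ is \emph{regular} if every $\lambda_i$ is
positive. The symbol $\doteq$ means equality up to a non-zero scalar.

Suppose that $q=1$ or that $q\in\C^\times$ is not a root of unity. The category
$\Rep_q$ of finite-dimensional $P$-graded $U_q(\mathfrak g)$-modules is
semisimple, and its simple objects $L(\mu)$ have the classical characters
\cite[\S10.1]{CP}. It is graded by $P/Q$. Multiplying its associator by a
3-cocycle $\phi$ on $P/Q$ gives a categorification $\Rep_q^\phi$.

Let $B(\mu)$ be the crystal of $L(\mu)$, with highest element $v_\mu$. We use
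the convention of \cite{Ka}: $\tf_i$ acts on the left factor of $x'\tensor x''$
if $\varphi_i(x')>\eps_i(x'')$, and on the right factor otherwise. Put
$\eps(x)=\sum\eps_i(x)\omega_i$, and let $B(\lambda,\mu;\gamma)$ be the set of
$x\in B(\mu)$ of weight $\mu-\gamma$ with $\eps_i(x)\le\lambda_i$ for all $i$.
Each such $x$ gives an embedding of crystals
$$\iota_x:B(\lambda+\mu-\gamma)\to B(\lambda)\tensor B(\mu),\qquad
v_{\lambda+\mu-\gamma}\mapsto v_\lambda\tensor x,$$
and the images are the connected components. We use two standard formulas
\cite{Ka,PRV,Lu}:
\begin{equation}\label{ecount}
N_{\lambda\mu}^{\lambda+\mu-\gamma}=|B(\lambda,\mu;\gamma)|
=\dim\{v\in L(\mu)_{\mu-\gamma}: e_i^{\lambda_i+1}v=0\text{ for all }i\}.
\end{equation}

\subsection{Webs}

Let $\cC$ be a categorification, which we may assume is strict. Reversing the
arrows or the tensor product gives two more, $\cC^{\rm op}$ and $\cC^{\rm rev}$.
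For an object $X$, define the \emph{web space}
$$W_\lambda^\nu(X)=\Hom(V_\nu,V_\lambda\tensor X).$$
Its elements have \emph{level} $\lambda$ and \emph{weight} $\nu-\lambda$. Put
$W(\lambda,\mu;\gamma)=W_\lambda^{\lambda+\mu-\gamma}(V_\mu)$. A web in this
space has \emph{depth} $\gamma$, and its \emph{height} is the height of
$\gamma$. We use the same words for longer tensor products and for crystal
elements. The space $W^*(\lambda,\mu;\gamma)$ of morphisms in the opposite
direction is dual to $W(\lambda,\mu;\gamma)$ by composition, and $c^*$ denotes a
dual basis vector.

Choose a non-zero $T=T_{\lambda,\mu}$ in each line $W(\lambda,\mu;0)$, equal to
the identity if $\lambda$ or $\mu$ is 0. A \emph{clasp} is the projection of a
product of simple objects onto its summand of depth 0. The \emph{H-map} is
$$H=T_{\mu,\lambda}T_{\lambda,\mu}^*:V_\lambda\tensor V_\mu\to V_\mu\tensor V_\lambda.$$
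The space $W(\lambda,\mu;k\alpha_i)$ is a line if $k\le\min(\lambda_i,\mu_i)$
and is zero otherwise. We write $\tau_i$ for a non-zero web of depth $\alpha_i$.

A morphism $k:X\to Y$ sends a web $a$ to $k(a)=(1\tensor k)a$. In particular,
$k$ may itself be a web. The \emph{join} of $f\in W_\lambda^\nu(X)$ and
$g\in W_\nu^{\nu'}(Y)$ is
$$f\jn g=(f\tensor1)g\in W_\lambda^{\nu'}(X\tensor Y).$$
By semisimplicity, once bases of all $W(\lambda,\mu;\gamma)$ are chosen, each
space $W_\eta^\nu(V_\lambda\tensor V_\mu)$ has one basis of webs $f(a)$ and
another of webs $c\jn g$. The entries of the transition matrix are the
\emph{$6j$-symbols}, and their height is $\hgt a+\hgt f$. They determine $\cC$
up to monoidal equivalence.

We say that $\cC$ is a \emph{twisted crystal category} if each
$W(\lambda,\mu;\gamma)$ has a basis labelled by $B(\lambda,\mu;\gamma)$ such that
\begin{equation}\label{ecrystal}
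f(a)\doteq c\jn g\quad\text{whenever $f,a,c,g$ have labels $x,z,z',z''$ and }
\iota_x(z)=z'\tensor z''.
\end{equation}
If all of the implied scalars are 1, this is the linear span of the category of
crystals. In general the scalars form a function on the components of triple
tensor products of crystals, and the pentagon equation is the 3-cocycle condition
on this function. Every such cocycle gives a categorification.

\begin{theorem}\label{thmain}
Every categorification of the fusion rules of $\mathfrak g$ is either a twisted
crystal category or is monoidally equivalent to some $\Rep_q^\phi$, where $q=1$
or $q$ is not a root of unity. The equivalence sends $V_\lambda$ to $L(\lambda)$.
\end{theorem}

\subsection{Adding a strand}

Given $a:V_{\nu'}\to V_\eta\tensor V_\nu$ and
$b:V_\eta\tensor V_\lambda\to V_{\lambda'}$, define an operator with
\emph{strand} $\eta$ by
$$[b|a]:W_\lambda^\nu(X)\to W_{\lambda'}^{\nu'}(X),\qquad
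[b|a]f=(b\tensor1)(1\tensor f)a.$$
It commutes with all morphisms $X\to Y$. Inserting $1=\sum_c cc^*$ on two
adjacent strands gives three identities:
\begin{align}
f(a)&=\sum_c c\jn[c^*|a]f,\label{esixj}\\
[b|a](f\jn g)&=\sum_c\,[b|c]f\jn[c^*|a]g,\label{eleibniz}\\
[b'|a'][b|a]&=\sum_c\,[b_c|a_c],\qquad a_c=[c^*|a']a,\quad
b_c=b'(1\tensor b)(c\tensor1).\label{eproduct}
\end{align}
The formula for $b_c$ is the formula for $a_c$ read in $\cC^{\rm op}$. We write
$a'\cdot a$ and $b'\cdot b$ for $a_T$ and $b_T$. The depth of $c$ is subtracted
from the depths of both $a_c$ and $b_c$, which limits the terms in
\eqref{eproduct}.

Let $S=S_\eta=[T^*|T]$. Then $S_\eta S_{\eta'}\doteq S_{\eta+\eta'}$ and
$Sa=T\cdot a$. Dually, we write $Sb=T^*\cdot b$.

\section{The $A_1$ relations}
\label{sa1}

Fix a node $i$ of the Dynkin diagram. Write $\alpha=\alpha_i$,
$\omega=\omega_i$, $\tau=\tau_i$, $V=V_\omega$, and $\delta=2\omega-\alpha$.
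Call a dominant weight $\zeta$ \emph{neutral} if $\zeta_i=0$; for example,
$\delta$ is neutral.

Keep only the summands of each $V_\lambda\tensor V_\mu$ whose depth is a multiple
of $\alpha$. Since depths add, this gives a monoidal category $\cC_i$, in which
all webs of such depths may be computed. If $\zeta$ is neutral, then
$V_\zeta\tensor V_\lambda$ is simple in $\cC_i$, so its H-map is invertible.
Moreover, for the cup $\tau:V_\delta\to V\tensor V$,
\begin{equation}\label{eslide}
(H\tensor1)(1\tensor H)(\tau\tensor1_{V_\zeta})
=\chi(\zeta)^{-1}(1_{V_\zeta}\tensor\tau)H
\end{equation}
for some scalar $\chi(\zeta)$, because both sides are non-zero vectors in the
same line. The same holds for the cap $\tau^*$. Thus, up to non-zero scalars,
neutral strands may be ignored.

The two zigzags are morphisms between simple objects of $\cC_i$, so that
$$(1\tensor\tau^*)(\tau\tensor1)=\kappa H,\qquad
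(\tau^*\tensor1)(1\tensor\tau)=\kappa'H$$
for some scalars $\kappa$ and $\kappa'$.

\begin{lemma}
$\kappa=0$ if and only if $\kappa'=0$.
\end{lemma}
\begin{proof}
The morphism $(1\tensor\tau^*\tensor1)(\tau\tensor\tau)$ equals both
$\kappa(H\tensor1)(1\tensor\tau)$ and $\kappa'(1\tensor H)(\tau\tensor1)$, and
the H-maps are invertible.
\end{proof}

Call the node \emph{crystalline} if $\kappa=\kappa'=0$ and \emph{quantum}
otherwise.

Consider a tensor product of $n\ge1$ copies of $V$ and some neutral objects. Its
space of webs of depth $\alpha$ has dimension $n-1$. Let $u_k$ be the web with a
cup on the $k$th and $(k+1)$st copies of $V$, and let $u_k^*$ be the
corresponding cap, with $u_k^*u_k=1$. (These are not in general dual bases.) The
matrix $(u_k^*u_l)$ is tridiagonal, and opposite off-diagonal entries are
non-zero multiples of $\kappa$ and $\kappa'$ with product $\kappa\kappa'$.

\begin{lemma}\label{lcups}
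The matrix $(u_k^*u_l)$ is invertible. Thus the $u_k$ are a basis, and so are
the $u_k^*$.
\end{lemma}
\begin{proof}
Its determinant satisfies $D_1=D_2=1$ and $D_{n+1}=D_n-\kappa\kappa'D_{n-1}$. If
$D_n$ is the first to vanish, then $\kappa\kappa'\ne0$ and $D_{n+1}\ne0$. So
$u_1,\dots,u_{n-1}$ become linearly independent when one strand is added on the
right. They were therefore independent to begin with, and they are a basis by the
dimension count. The same holds for the caps, which contradicts $D_n=0$.
\end{proof}

Embed each $V_\lambda$ in $V_\zeta\tensor V^{\tensor\lambda_i}$ with $\zeta$
neutral. In a product of such blocks, call $k$ a \emph{junction} if the cup $u_k$
connects two different blocks. The product of the clasps on the blocks kills the
other $u_k$, and its image is killed by the other $u_k^*$. By counting
dimensions, this describes its kernel and image exactly. In particular, the
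clasped junction cups are a basis of the clasped web space, and the junction caps
restrict to a basis of its dual.

\begin{lemma}\label{lheightone}
Consider webs of depth $\alpha$ in $V_\eta\tensor V_\lambda\tensor V_\mu$.
Whenever the webs named are defined:
\begin{itemize}
\item[(a)] $S_\eta\tau\ne0$.
\item[(b)] If $i$ is crystalline, then $\tau(T)\doteq T\jn\tau$. Also
$T(\tau)\doteq\tau\jn T$ if $\lambda_i>0$, and $T(\tau)\doteq T\jn\tau$ if
$\lambda_i=0$.
\item[(c)] If $i$ is quantum and $\eta_i,\lambda_i,\mu_i>0$, then
$T^*(1\tensor\tau^*)(\tau\tensor1)\ne0$ and $\tau\cdot T\ne0$.
\end{itemize}
\end{lemma}
\begin{proof}
If one of $\eta_i,\lambda_i,\mu_i$ is zero, the space is at most a line and the
claims are immediate. Otherwise the junctions are $\eta_i$ and
$N=\eta_i+\lambda_i$. Their clasped cups are multiples of $\tau\jn T$ and
$\tau(T)$. These are independent, which is (a) by \eqref{esixj}. If $i$ is
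crystalline, the clasps fix the junction cups. Then $T(\tau)$ and $\tau\jn T$ are
multiples of $u_{\eta_i}$, and the other two webs are multiples of $u_N$.

For (c), write $\tau\jn T=\sum_{k<N}c_ku_k$. It is killed by $u_k^*$ for
$\eta_i<k<N$. If $c_{N-1}$ were zero, these three-term equations would give
$c_k=0$ for all $k\ge\eta_i$, and the clasps would kill $\tau\jn T$. Hence
$u_N^*(\tau\jn T)\ne0$, which is the first claim. Since $u_N^*$ kills $T(\tau)$,
that web is not a multiple of $\tau\jn T$, which is the second claim.
\end{proof}

\subsection{Adjacent nodes}

\begin{theorem}\label{thdichotomy}
Either all nodes are crystalline or all nodes are quantum.
\end{theorem}

We first need a substitute for the fact that a highest weight of
$\mathfrak{sl}(2)$ cannot be negative.

\begin{lemma}\label{lnegative}
Let $j$ be a quantum node, and let $E=[\tau_j^*|T]$ with strand $\omega_j$. If
$g\in W_\lambda^\nu(X)$, $\lambda_j>\nu_j$, and $Eg=0$, then $S_\eta g=0$ for
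some $\eta$.
\end{lemma}
\begin{proof}
Use the notation above for the node $j$. Let $F=[T^*|\tau]$ and
$D=[\tau^*|\tau]$, with strand $\omega$. In $V\tensor V\tensor V_\nu$, write
$\tau\jn T=c_1T(\tau)+c_2\tau(T)$, where the last term is absent if $\nu_j=0$.
By \eqref{eproduct} and Lemma~\ref{lheightone}(c),
$$c_1FE+c_2S_\omega D=[T^*(1\tensor\tau^*)(\tau\tensor1)\,|\,T]\doteq S_\delta.$$
This settles the case $\nu_j=0$. If $\nu_j>0$, then
$ED=[\tau^*\cdot\tau^*|T\cdot\tau]$ and $DE=[\tau^*\cdot\tau^*|\tau\cdot T]$; the
terms with $c=\tau$ vanish because $W^*(\delta,\lambda;\alpha)=0$. Since
$\tau\cdot T\ne0$, it follows that $EDg=0$. The operator $D$ lowers $\lambda_j$
and $\nu_j$ by 1. By induction some $S_\eta$ kills $Dg$, and then
$S_{\eta+\delta}$ kills $g$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thdichotomy}]
Suppose that a crystalline node $i$ is adjacent to a quantum node $j$. Let
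$\delta=2\omega_j-\alpha_j$, so that $\delta_i>0$. Let $E_j=[\tau_j^*|T]$ and
$F_i=[T^*|\tau_i]$, with strands $\omega_j$ and $\omega_i$. By \eqref{eproduct}
and Lemma~\ref{lheightone}(b), $F_iS_{\omega_i}=0$. On $W_\lambda^\nu(X)$ with
$\lambda_j,\nu_i>0$, we also have
$$E_jF_i=[\tau_j^*\cdot T^*|T\cdot\tau_i]\doteq
[T^*\cdot\tau_j^*|\tau_i\cdot T]=F_iE_j,$$
because each of the four products is given by an invertible $1\times1$ matrix of
$6j$-symbols.

Let $\lambda=4\omega_j$ and $X=V_{\omega_j}^{\tensor4}$. Let
$f\in W_\lambda^{4\delta}(X)$ consist of four nested cups whose left ends are
projected to $V_\lambda$. The level of $E_jf$ has positive $i$th coordinate.
Since $\omega_i$ is neutral for $j$, the operator $S_{\omega_i}$ is bijective on
webs whose depth is a multiple of $\alpha_j$. So $E_jf$ is in its image, and
$$E_jF_if\doteq F_iE_jf=0.$$
Lemma~\ref{lnegative} applies to $F_if$, because
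$-\langle\alpha_i,\alpha_j^\vee\rangle<4$. Therefore $F'f=0$ for some operator
$F'=[T^*|\tau_i]\doteq S_\eta F_i$.

Now let $g\in W_{4\delta}^{4\delta+\lambda}(X)$ be non-zero. Then
$$F'(f\jn g)=Sf\jn F'g+F'f\jn[\tau_i^*|\tau_i]g=0,$$
where $F'g=0$ because $\lambda-\alpha_i$ is not a weight of $X$. Let
$k:X\tensor X\to V_{4\delta}$ consist of four nested caps. The web $k(f\jn g)$
contains four invertible zigzags, so it is a non-zero multiple of
$T_{\lambda,4\delta}$. Thus $F'T_{\lambda,4\delta}=0$. Since $\lambda_i=0$, this
contradicts Lemma~\ref{lheightone}(b).
\end{proof}

\section{The crystal case}
\label{scrystal}

\begin{theorem}\label{thcrystal}
If all nodes are crystalline, then $\cC$ is a twisted crystal category.
\end{theorem}

The proof is by induction on height. Fix $h\ge2$. Assume that there are labelled
bases in heights less than $h$, and that \eqref{ecrystal} holds when
$\hgt a+\hgt f<h$. For $h=2$ this is Lemma~\ref{lheightone}(b). The dual bases
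satisfy the same hypothesis in $\cC^{\rm op}$, so each statement below has a dual.

Let $f$ be a basis web with level $\lambda$ and label $x$. By \eqref{ecrystal}
with $a=T$, the web $Sf$ is a non-zero multiple of the basis web with the same
label, and $[b|T]f=0$ when $b$ has positive height. Given a node $i$, say that
$f$ is \emph{slack} if $\eps_i(x)<\lambda_i$ and \emph{tight} if
$\eps_i(x)=\lambda_i$. If $\hgt f\le h-2$, then \eqref{ecrystal} with $a=\tau_i$
gives
\begin{equation}\label{ecolumn}
f(\tau_i)\doteq\begin{cases}
\tau_i\jn(\text{the basis web with label }x)&\text{if $f$ is slack,}\\
T\jn[T^*|\tau_i]f&\text{if $f$ is tight.}
\end{cases}
\end{equation}
In the tight case, $[T^*|\tau_i]f$ is a non-zero multiple of the basis web with
label $\tf_ix$.

We will use the tensor product rule in the following form. Suppose that a join
$f'\jn f''$ of basis webs has level $\lambda$ and label $x'\tensor x''$, with
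$\eps_i(x'\tensor x'')=\lambda_i$. The level of $f''$ has $i$th coordinate
$\lambda_i-\eps_i(x')+\varphi_i(x')$. Hence:
\begin{itemize}
\item[($*$)] Either $f''$ is tight and $\tf_i$ acts on $x''$, or else $f''$ is
slack, $f'$ is tight, and $\tf_i$ acts on $x'$.
\end{itemize}

\subsection{H-moves}

An H-move lets us break a web into two webs of smaller height. For
$g\in W(\lambda,\mu;\gamma)$, define
$$H_jg=H(g\jn T),\qquad H:V_\mu\tensor V_{\omega_j}\to V_{\omega_j}\tensor V_\mu.$$
Call $g$ \emph{extendable} if, for every $j$, the clasp of
$V_\mu\tensor V_{\omega_j}$ fixes $g\jn T$. On extendable webs, $H_j$ is
injective, and $H_j$ and its dual preserve the pairing between $W$ and $W^*$.

For $x=\tf_{i_n}\cdots\tf_{i_1}v_\mu\in B(\mu)$, the element
$x\tensor v_{\omega_j}$ lies in the highest component of
$B(\mu)\tensor B(\omega_j)$. Its counterpart in $B(\omega_j)\tensor B(\mu)$ is
$$H_jx=\tf_{i_n}\cdots\tf_{i_1}(v_{\omega_j}\tensor v_\mu).$$
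The map $x\mapsto H_jx$ is injective and commutes with every $\te_i$.

\begin{lemma}\label{lhmove}
\begin{itemize}
\item[(a)] A basis web $f$ of height less than $h$ and label $x$ is extendable,
and $H_jf$ is a non-zero multiple of the join with label $H_jx$.
\item[(b)] The operators $[b|\tau_i]$ preserve extendability and commute with
$H_j$ up to non-zero scalars.
\item[(c)] If $x$ has height at least 2, then for some $j$ both factors of $H_jx$
have positive height.
\end{itemize}
\end{lemma}
\begin{proof}
Part (a) is \eqref{ecrystal} applied to $T_{\mu,\omega_j}(a)$ and
$T_{\omega_j,\mu}(a)$. For (b), the operator is defined on $W_\lambda^\nu(X)$
only when $\nu_i>0$. So \eqref{eleibniz} and Lemma~\ref{lheightone}(b) give
$[b|\tau_i](g\jn T)\doteq[b|\tau_i]g\jn T$. The operator also commutes with the
clasp and with $H$.

For (c), if all of $i_1,\dots,i_n$ are equal, take $j=i_1$. The first Kashiwara
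operator then acts on the left factor and the second on the right. Otherwise let
$j$ be the first index different from $i_1$. The operators before it act on the
right factor, and $\tf_j$ acts on the left.
\end{proof}

\begin{lemma}\label{lcolumn}
Equation \eqref{ecolumn} also holds when $\hgt f=h-1$.
\end{lemma}
\begin{proof}
Suppose that $f$ is slack. Then $f\doteq S_{\omega_i}f_0$ for a basis web $f_0$
with the same label. In the expansion \eqref{eproduct} of
$[b|\tau_i]S_{\omega_i}$, only $c=\tau_i$ contributes, by
Lemma~\ref{lheightone}(b). Thus $[b|\tau_i]f\doteq[b_c|T]f_0$. This is zero
unless $b$ has depth $\alpha_i$, in which case it is a multiple of the basis web
with label $x$. The multiple is non-zero because $f(\tau_i)\ne0$.

Suppose that $f$ is tight. We must show that $[b|\tau_i]f=0$ if $b$ has positive
height. By Lemma~\ref{lhmove}, it is enough to show that $[b|\tau_i]H_jf=0$ for
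one $j$. There are three cases.
\begin{itemize}
\item[1.] $h\ge3$. Choose $j$ so that $H_jf\doteq f'\jn f''$ with both heights at
most $h-2$. Apply \eqref{eleibniz} and ($*$). If $f''$ is tight, the only term is
$c=T$, and $[b|T]f'=0$. Otherwise the only term is $c=\tau_i$, and
$[b|\tau_i]f'=0$ because $f'$ is tight.
\item[2.] $h=2$ and $f=\tau_k$ with $k\ne i$, so that $\lambda_i=0$. Then
$H_if\doteq T\jn\tau_k$. The second factor has level $\lambda+\omega_i$, so it is
slack. By the slack case, the only term of \eqref{eleibniz} is $c=\tau_i$, and
$[b|\tau_i]T=0$ because $\lambda_i=0$.
\item[3.] $h=2$ and $f=\tau_i$, so that $\lambda_i=1$. Here we compute directly.
The only possible $b$ is $\tau_i^*$. In $\cC_i$, the object $V_\lambda$ is a
single strand $V_{\omega_i}$ together with a neutral strand. The cup $f$ and the
cap $b$ meet along this strand in a zigzag, which is zero.\qedhere
\end{itemize}
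\end{proof}

\subsection{Equinumeration}

Fix a depth $\beta$ of height $h$, and call $\eta$ \emph{large} if every
$\eta_i\ge h$. Let $z\in B(\mu)$ have weight $\mu-\beta$. A \emph{candidate} for
$z$ is a web $[T^*|\tau_i]f\in W(\eta,\mu;\beta)$, where $f$ is a basis web that
has label $\te_iz$ and is tight for $i$. If $\eta$ is large, every $z$ has a
candidate: choose $i$ with $\te_iz\ne0$, and take $f$ of level $\eps(\te_iz)$. By
\eqref{eproduct} and Lemma~\ref{lheightone}(a), $S$ takes candidates to non-zero
multiples of candidates.

\begin{lemma}\label{ltensor}
Let $f'\jn f''$ be as in $(*)$, of total height $h-1$, and suppose that
$\tf_i(x'\tensor x'')=z'\tensor z''\ne0$. Then
$[T^*|\tau_i](f'\jn f'')\doteq g'\jn g''$. Here $g'$ is the basis web with label
$z'$ if $z'$ has height less than $h$, and is a candidate for $z'$ otherwise; and
likewise for $g''$.
\end{lemma}
\begin{proof}
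By \eqref{eleibniz} and Lemma~\ref{lcolumn}, the left side is
$Sf'\jn[T^*|\tau_i]f''$ if $f''$ is tight, and it is
$[T^*|\tau_i]f'\jn[\tau_i^*|\tau_i]f''$ if $f''$ is slack. These are the two
cases of ($*$).
\end{proof}

\begin{lemma}\label{lbasis}
Let $\eta$ be large. The candidates for $z$ in $W(\eta,\mu;\beta)$ are non-zero
and proportional. One candidate for each $z$ gives a basis, and the candidates in
$\cC^{\rm op}$ give the dual basis up to scalars.
\end{lemma}
\begin{proof}
Choose $j$ for $z$ as in Lemma~\ref{lhmove}(c). A candidate $g$ for $z$ is
extendable. By Lemmas~\ref{lhmove} and \ref{ltensor}, $H_jg$ is a non-zero
multiple of the join of basis webs with label $H_jz$. This proves the first
claim. Now apply the dual H-move to a dual candidate for an element $\hat z$. The
result is either a non-zero multiple of the dual join with label $H_j\hat z$, or
a dual join with one factor of height 0. So its pairing with $H_jg$ is non-zero
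exactly when $\hat z=z$. The chosen candidates are therefore linearly
independent, and by \eqref{ecount} there are $\dim W(\eta,\mu;\beta)$ of them.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thcrystal}]
Let $\eta$ be large, let $\lambda$ and $\mu$ be arbitrary, and consider webs of
depth $\beta$ in $V_\eta\tensor V_\lambda\tensor V_\mu$. Since $\eta+\lambda$ is
also large, we now have a full basis of joins. It is labelled by the elements of
$B(\lambda)\tensor B(\mu)$ of weight $\lambda+\mu-\beta$.

Consider $f(a)$, where $f$ and $a$ are basis webs with labels $x$ and $z$ and $a$
has positive height. Then $a\doteq[T^*|\tau_i]a_0$ for a tight basis web $a_0$
with label $\te_iz$. By induction, $f(a_0)$ is a non-zero multiple of the join
with label $\iota_x(\te_iz)$. Since $f(a)\doteq[T^*|\tau_i]f(a_0)$,
Lemma~\ref{ltensor} gives \eqref{ecrystal} for $f(a)$.

The same holds in $\cC^{\rm op}$. The subspace
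$\{f(T):f\in W(\lambda,\mu;\beta)\}$ is the annihilator of these dual webs, so it
is spanned by the remaining joins. Their labels are the highest elements
$v_\lambda\tensor x$ with $x\in B(\lambda,\mu;\beta)$. Thus
$W(\lambda,\mu;\beta)$ has a basis $\{f_x\}$ such that
$$f_x(T)=T\jn g_x,$$
where $g_x$ is a candidate for $x$. In particular, $S_\eta$ is injective in
height $h$ for large $\eta$, and hence for all $\eta$. Since $S$ preserves
candidates, the basis $\{f_x\}$ is independent of $\eta$, agrees with
Lemma~\ref{lbasis} when $\lambda$ is large, and is preserved by every $S$, all up
to scalars. This proves \eqref{ecrystal} in height $h$ for large $\eta$.

Finally, let $\eta$ be arbitrary and let $S$ have a large strand. If $\hgt g\le h$
and $c$ has positive height, then $S[c^*|T]g\doteq[Sc^*|T]g=0$, so $[c^*|T]g=0$.
By \eqref{eleibniz}, $S(c'\jn g)=Sc'\jn Sg$ for every web $c'$. Also
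$S(f(a))=f(Sa)$. Therefore $S$ is injective on the triple web space, and it
carries the two sides of \eqref{ecrystal} to proportional webs. This completes
the induction.
\end{proof}

\section{The quantum case}
\label{squantum}

\begin{theorem}\label{thquantum}
If all nodes are quantum, then $\cC$ is equivalent to some $\Rep_q^\phi$.
\end{theorem}

We first match the $6j$-symbols of height at most 1 with those of a twisted
quantum group. We then show that they determine the rest.

\subsection{The parameters}

\begin{lemma}
The webs $T$ can be chosen so that $(T\tensor1)T=(1\tensor T)T$.
\end{lemma}
\begin{proof}
The ratio of the two sides is a normalized 3-cocycle $\Omega$ on the free
commutative monoid of dominant weights. The third cohomology of this monoid is
$\Hom(\Lambda^3P,\C^\times)$, and the class of $\Omega$ is its antisymmetrization
$\hat\Omega$.

Fix a node $i$ and a neutral weight $\zeta$, and work in $\cC_i$. The H-maps
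extend to a natural isomorphism $H_X:V_\zeta\tensor X\to X\tensor V_\zeta$.
Tensoring with $V_\zeta$ is fully faithful, so the equation
$$(1\tensor H_Y)(H_X\tensor1)=H_{X\tensor Y}(1\tensor G_{X,Y})$$
defines an automorphism $G_{X,Y}$ of $X\tensor Y$. Moving $V_\zeta$ across three
objects shows that $G$ is a monoidal structure on the identity functor. On the
highest summand of $V_\lambda\tensor V_\mu$, it is
$\Omega(\zeta,\lambda,\mu)\Omega(\lambda,\mu,\zeta)/\Omega(\lambda,\zeta,\mu)$,
up to an overall inversion. This autoequivalence therefore multiplies the H-map
of $V_\lambda\tensor V_\mu$ by $s(\lambda,\mu)=\hat\Omega(\zeta,\lambda,\mu)^{\pm1}$.
It multiplies the cup and the cap by reciprocal scalars.

Applying it to the non-zero zigzag gives $s(\delta,\omega)=1$. Applying it to
\eqref{eslide} gives $s(\omega,\zeta')^2=s(\delta,\zeta')$ for neutral $\zeta'$.
Hence $\hat\Omega(\zeta,\alpha_i,\cdot)=1$ for all neutral $\zeta$. These weights
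and $\omega_i$ generate $P$, and $\hat\Omega$ is alternating, so
$\hat\Omega(\cdot,\alpha_i,\cdot)=1$. Thus $\hat\Omega$ factors through
$\Lambda^3(P/Q)$, which vanishes because $P/Q$ is generated by two elements.
\end{proof}

Make this choice, so that $S_\eta S_{\eta'}=S_{\eta+\eta'}$. Fix $i$ again. The
scalar $\chi(\zeta)$ in \eqref{eslide} is now multiplicative in $\zeta$. Write
$[n]=[n]_i=(q_i^n-q_i^{-n})/(q_i-q_i^{-1})$, understood as a Laurent polynomial,
and choose $q_i$ and $p$ in $\C^\times$ with
\begin{equation}\label{ekappa}
\kappa=-\frac1{p[2]},\qquad\kappa'=-\frac p{[2]}.
\end{equation}
Extend $\chi$ to a character $\chi_i$ of $P$ with $\chi_i(\omega_i)=p$. We are
free to invert $q_i$, and to \emph{flip} the node by negating both $q_i$ and $p$.

Identify each product of copies of $V$ and neutral objects with
$V_\zeta\tensor V^{\tensor n}$, by moving the neutral strands to the left. There
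put $u_k=(1\tensor\tau\tensor1)T$, where $T$ is the iterated web of depth 0. Then
$u_{k+1}^*u_k=\kappa$ and $u_k^*u_{k+1}=\kappa'$. In these coordinates, the maps
$f\mapsto T(f)$ and $f\mapsto T\jn f$ are inclusions. Adding $V_\eta$ on the left
by $f\mapsto f(T)$ sends $u_k$ to $u_{k+\eta_i}$. Adding $V_{m\omega+\zeta}$ on
the right by $f\mapsto f\jn T$ multiplies $u_k$ by $\chi_i(\zeta)^{-1}$, and
dually multiplies $u_k^*$ by $\chi_i(\zeta)$. This proves:

\begin{lemma}\label{lparams}
In suitable bases, the $6j$-symbols of height at most 1 depend only on the
parameters $q_i$ and $\chi_i$.
\end{lemma}

For $n=\nu_i$, define
$$a_\nu=\sum_{k=1}^np^{n-k}[n+1-k]u_k,\qquad
b_\nu=\sum_{k=1}^np^{k-n}[n+1-k]u_k^*.$$
By \eqref{ekappa}, $u_k^*a_\nu=0=b_\nu u_k$ for $k\ge2$. So these lie in
$W(\omega,\nu;\alpha)$ and $W^*(\omega,\nu;\alpha)$. For $n\ge1$ we have
$u_1^*a_\nu=p^{n-1}[n+1]/[2]$. By Lemma~\ref{lcups}, it follows that $[n]\ne0$
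for all $n\ge1$. On $W_\lambda^\nu(X)$, put
$$F_i=[T^*|a_\nu],\qquad E_i=-[2]\,[b_\lambda|T].$$
Let $M(X)_y$ be the direct limit of the spaces $W_\lambda^{\lambda+y}(X)$ under
the maps $S$, and let $M(X)=\bigoplus_yM(X)_y$.

\begin{lemma}
The operators $E_i$ and $F_i$ commute with $S$. On $M(X)_y$,
\begin{equation}\label{ecomm}
E_iF_j-F_jE_i=\delta_{ij}\,\chi_i(y)[y_i]_i.
\end{equation}
\end{lemma}
\begin{proof}
In the coordinates above, $a_\nu(T)$ and $T(a_{\eta+\nu})$ differ only by cups
$u_k$ with $k\le\eta_i$. The clasp of weight $\eta+\omega$ kills these. Hence
$T\cdot a_\nu=a_{\eta+\nu}\cdot T$, and dually
$T^*\cdot b_\lambda=b_{\eta+\lambda}\cdot T^*$. This proves the first claim. It
also shows that the terms with $c=T$ in the expansions \eqref{eproduct} of
$E_iF_j$ and $F_jE_i$ are equal.

The only other term is $c=\tau$, for $i=j$. Let $m=\lambda_i$ and $n=\nu_i$.
Apart from the factor $-[2]$ in $E_i$, the pair $(b_c,a_c)$ is
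\begin{align*}
&\bigl(\chi_i(\lambda)^{-1}[m+2]\,T^*/[2],\ -\chi_i(\nu)[n]\,T/[2]\bigr)
&&\text{for }E_iF_i,\\
&\bigl(-\chi_i(\lambda)^{-1}[m]\,T^*/[2],\ \chi_i(\nu)[n+2]\,T/[2]\bigr)
&&\text{for }F_iE_i.
\end{align*}
Since $[n][m+2]-[n+2][m]=[2][n-m]$, the commutator is
$\chi_i(\nu-\lambda)[n-m]S_\delta$.
\end{proof}

By \eqref{ecount}, $\dim M(V_\mu)_y\le\dim L(\mu)_y$. The webs $T$ give a
non-zero vector $v\in M(V_\mu)_\mu$. These two facts constrain the parameters.
Let $d_i=(\alpha_i,\alpha_i)/2$, with $d_i=1$ for short roots.

\begin{lemma}\label{lserre}
The parameters can be chosen so that $q_i=q^{d_i}$, where $q=1$ or $q$ is not a
root of unity, and so that $\chi_i(\alpha_i)=1$ and
$\chi_i(\alpha_j)\chi_j(\alpha_i)=1$ for all $i$ and $j$.
\end{lemma}
\begin{proof}
For $\mu=\omega_i$ we have $F_iv\ne0$ and $F_i^2v=0$. Applying $E_i$ to the
latter gives $\chi_i(\alpha_i)=1$. Thus $E_i$ and $\chi_i^{-1}F_i$ satisfy the
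relations of quantum $\mathfrak{sl}(2)$. Since $M(V_\mu)$ is finite-dimensional
and no $[n]_i$ with $n\ge1$ vanishes, $E_i$ is injective on weights $y$ with
$y_i<0$.

For $i\ne j$, put $t=\chi_i(\alpha_j)^{-1}$ and
$\epsilon=\chi_i(\alpha_j)\chi_j(\alpha_i)$. If the nodes are not adjacent, take
$\mu=\omega_i+\omega_j$. The vector $(F_iF_j-tF_jF_i)v$ is killed by $E_i$ and
has $y_i=-1$, so it is zero. Applying $E_j$ gives $\epsilon=1$.

Suppose that $\langle\alpha_j,\alpha_i^\vee\rangle=-1$, and put
$r=-\langle\alpha_i,\alpha_j^\vee\rangle$. Take $\mu=2\omega_i+n\omega_j$. For
the same reason,
$$(F_i^2F_j-t[2]_iF_iF_jF_i+t^2F_jF_i^2)v=0.$$
Applying $E_j$ and using $F_i^2v\ne0$, we get
$$[n]_j-\epsilon^{-1}[2]_i[n+r]_j+\epsilon^{-2}[n+2r]_j=0\qquad(n\ge0).$$
Compare this with $[n]_j-(q_j^r+q_j^{-r})[n+r]_j+[n+2r]_j=0$. The last two
sequences are linearly independent, because $[r]_j\ne0$. Therefore $\epsilon^2=1$
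and $[2]_i=\epsilon(q_j^r+q_j^{-r})$. Flipping $i$ negates $\epsilon$.

Root the Dynkin diagram at a short node, with parameter $q$. Every other node $i$
has a parent $j$ with $\langle\alpha_j,\alpha_i^\vee\rangle=-1$. Working outward,
we can arrange that $\epsilon=1$ and $q_i=q_j^r$ on every edge. Since
$[n]_q\ne0$, either $q=\pm1$ or $q$ is not a root of unity. If $q=-1$, flip all
nodes with $d_i$ odd, which changes no $\epsilon$.
\end{proof}

\subsection{The algebraic model}

\begin{lemma}\label{lmodel}
Any parameters as in Lemma~\ref{lserre} occur in some $\Rep_q^\phi$.
\end{lemma}
\begin{proof}
Order the nodes. Choose characters $A_i$ of $P$ with
$A_i(\alpha_j)=\chi_i(\alpha_j)$ for $i<j$ and $A_i(\alpha_j)=1$ for $i\ge j$.
Put $B_i=\chi_i/A_i$, so that $A_i(\alpha_j)B_j(\alpha_i)=1$. On the weight space
$y$ of a $U_q(\mathfrak g)$-module, put
\begin{equation}\label{erescale}
E_i=A_i(y)e_i,\qquad F_i=B_i(y)f_i.
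\end{equation}
The usual commutation relations for $e_i$ and $f_j$ become \eqref{ecomm}. Choose
$\sigma:P\times P\to\C^\times$ with
$$\sigma(y+\alpha_i,y')=A_i(y')^{-1}\sigma(y,y'),\qquad
\sigma(y,y'+\alpha_i)=B_i(y)\sigma(y,y').$$
These conditions are consistent, and they make the coboundary of $\sigma$
invariant under $Q$ in each variable. Conjugating the usual action on a tensor
product by $\sigma$ gives the operators
$$E_i\tensor1+\chi_i(y)q_i^{y_i}\,1\tensor E_i,\qquad
\chi_i(y')q_i^{-y'_i}\,F_i\tensor1+1\tensor F_i$$
on vectors of weights $y$ and $y'$. This tensor product is strictly associative.
It gives a category equivalent to $\Rep_q^\phi$, where $\phi^{\pm1}$ is the
coboundary of $\sigma$.

In this category, let $T$ send a highest vector to the product of highest
vectors. Let $w_0$ be the highest vector of $L(\omega_i)$ and $w_1=F_iw_0$. The
cup is $w_0\tensor w_1-pq_i\,w_1\tensor w_0$. The cap takes the values
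$q_i^{-1}/[2]$ on $w_0\tensor w_1$ and $-1/(p[2])$ on $w_1\tensor w_0$. This
gives \eqref{ekappa}. Moving a neutral highest vector of weight $\zeta$ leftward
across $w_1$ gives a factor $\chi_i(\zeta)^{-1}$, which is \eqref{eslide}.
\end{proof}

\subsection{Isomorphism and equinumeration}

\begin{lemma}\label{lequinum}
Under \eqref{erescale}, $M(V_\mu)\cong L(\mu)$. The map
$W(\lambda,\mu;\gamma)\to M(V_\mu)_{\mu-\gamma}$ is injective, and its image is
the common kernel of the operators $E_i^{\lambda_i+1}$.
\end{lemma}
\begin{proof}
The relations \eqref{ecomm} have a unique simple module of highest weight $\mu$,
which must be $L(\mu)$. It is a subquotient of $M(V_\mu)$, and it is all of
$M(V_\mu)$ by the dimension bound.

In particular, $M(V_\nu)$ is generated from its highest vector by the $F_i$. So
for any web $a\in W(\eta,\nu;\gamma)$ with $\gamma\ne0$, and any $S$ with a
sufficiently large strand,
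\begin{equation}\label{egenerate}
Sa=\sum_i\tau_i\cdot a_i
\end{equation}
for some webs $a_i$, where each $\tau_i$ has strand $\rho$. The same holds in
$\cC^{\rm op}$.

Call a web \emph{null} if its image in $M$ is zero. Each $[\tau_i^*|T]$ is a
multiple of some $SE_i$, so it preserves null webs. By the dual of
\eqref{egenerate}, $S[b|T]=\sum_i[\tau_i^*|T][b_i|T]$ when $b$ has positive
height. By induction, every $[b|T]$ preserves null webs. Suppose that $f\ne0$ is
null and of least height, and choose $\eta$ with $S_\eta f=0$. Then every term of
$f(T)=\sum_cc\jn[c^*|T]f$ vanishes, a contradiction.

Finally, $E_i$ lowers $\lambda_i$ by 1 and kills webs with $\lambda_i=0$. So the
image lies in the stated kernel, and it fills the kernel by \eqref{ecount}.
\end{proof}

Thus $S$ is injective, and a web of positive height that is killed by every
$E_i$ is zero. The same holds in $\cC^{\rm op}$ and $\cC^{\rm rev}$.

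Let $\cC'$ be the model of Lemma~\ref{lmodel} with the same parameters as $\cC$.
Lemma~\ref{lequinum} gives isomorphisms
$$\theta:W(\lambda,\mu;\gamma)\to W'(\lambda,\mu;\gamma)$$
that preserve $T$ and commute with $S$, $E_i$, and $F_i$. In the opposite
categories it gives isomorphisms $\theta^*:W^*\to W'^*$. A web of height 1 is a
multiple of some $SF_iT$. So in heights at most 1, $\theta$ is the identification
of Lemma~\ref{lparams}, and $\theta$ and $\theta^*$ preserve the pairing.

Call a pair $(b,a)$ \emph{good} if $\theta[b|a]=[\theta^*b|\theta a]\theta$ on
$W_\lambda^\nu(V_\mu)$ for every $\mu$. Define good pairs in $\cC^{\rm op}$ in
the same way.

\begin{lemma}\label{lgood}
Let $h\ge2$, and suppose that $\theta$ and $\theta^*$ preserve the pairing in
heights less than $h$. Then every pair with $\min(\hgt a,\hgt b)<h$ is good, in
both $\cC$ and $\cC^{\rm op}$.
\end{lemma}
\begin{proof}
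The operators $[T^*|\tau_i]$ and $[\tau_j^*|T]$ are multiples of $SF_i$ and
$SE_j$. By \eqref{eproduct} and Lemma~\ref{lheightone}(c),
$S_{\omega_i}[\tau_j^*|\tau_i]$ is a linear combination of $F_i[\tau_j^*|T]$ and,
if $i=j$, an operator $S$. All coefficients here come from $6j$-symbols of height
at most 1. Since $S$ is injective, pairs with both heights at most 1 are good.

For the other pairs, use induction on $n=\hgt a+\hgt b$, in both categories at
once. By \eqref{egenerate}, write $Sa=\sum a'\cdot a''$ and $Sb=\sum b'\cdot b''$.
Here $a'$ and $b'$ have strand $\rho$ and heights $\min(1,\hgt a)$ and
$\min(1,\hgt b)$. Expand
$$S[b|a]-\sum[b'|a'][b''|a'']$$
by \eqref{eproduct}. The terms with $c=T$ cancel. This expresses $S[b|a]$ through
good pairs, among them the pairs $(b_c,a_c)$ with
$1\le\hgt c\le\min(\hgt a,\hgt b)$.

It remains to see that $\theta$ and $\theta^*$ carry this expression to the
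corresponding one in $\cC'$. Since $\hgt c<h$, the webs $\theta c$ and
$\theta^*c^*$ are dual bases. Each $a_c$ is $[c^*|T]a$ or $[c^*|a']a''$. These
operators come from good pairs, because $\hgt c+1<n$. Dually, the same holds for
each $b_c$. Since $S$ is injective, $(b,a)$ is good.
\end{proof}

\begin{lemma}\label{lpairing}
The maps $\theta$ and $\theta^*$ preserve the pairing in all heights.
\end{lemma}
\begin{proof}
Let $\theta^\dagger$ be the inverse transpose of $\theta^*$. Suppose that
$\theta^\dagger=\theta$ in heights less than $h$, where $h\ge2$. Let $\beta$ have
height $h$, and let $\eta$ be regular. The space of webs of depth $\beta$ in
$V_\eta\tensor V_\lambda\tensor V_\mu$ has two decompositions
$$\bigoplus_\gamma R_\gamma=\bigoplus_\gamma L_\gamma.$$
Here $R_\gamma$ is spanned by the $f(a)$ with $f$ of depth $\gamma$, and
$L_\gamma$ by the $c\jn g$ with $c$ of depth $\gamma$. Define maps $\Theta$ and
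$\Theta^\dagger$ to the corresponding space of $\cC'$ by applying $\theta$,
respectively $\theta^\dagger$, to both $f$ and $a$. Their difference takes values
in $R'_0\oplus R'_\beta$.

Let $\xi=\tau_i\jn g$ and $\xi'=\theta\tau_i\jn\theta g$. By Lemma~\ref{lgood}
and \eqref{esixj}, $\Theta\xi$ and $\xi'$ have the same components outside
$L'_\beta$. The $R$-coordinates of $\xi$ are the pairings of $g$ with the dual
webs $a^*(1\tensor f^*)(\tau_i\tensor1)$. Such a web has height $h-1$ and is
obtained from $f^*$ by a good pair of $\cC^{\rm op}$. Hence
$\Theta^\dagger\xi=\xi'$, and
$$d=(\Theta^\dagger-\Theta)\xi\in L'_\beta\cap(R'_0\oplus R'_\beta).$$
We claim that $d=0$ in each of two cases.
\begin{itemize}
\item[1.] $\mu$ is regular. Write $d=c\jn T$. Its components in all
$R'_{\alpha_j}$ vanish. This says that $c$ is killed by every $E_j$ of
$\cC'^{\,\rm rev}$, so $c=0$.
\item[2.] $\theta^\dagger=\theta$ on $W(\eta,\lambda+\mu;\beta)$. Then $d$ has no
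component in $R'_0$, so $d=f(T)$. It has no component in $L'_0$, so $Sf=0$ and
$f=0$.
\end{itemize}
As $i$ and $g$ vary, the $R_\beta$-components of the webs $\xi$ span
$R_\beta\cong W(\lambda,\mu;\beta)$. Indeed, a dual web that annihilates them is
killed by every $E_i$ of $\cC^{\rm op}$. So in either case,
$\theta^\dagger=\theta$ on $W(\lambda,\mu;\beta)$.

Case 1 proves this when $\mu$ is regular. Case 2 then proves it when
$\lambda+\mu$ is regular. Since $\eta+\lambda+\mu$ is always regular, a second
use of case 2 proves it in general.
\end{proof}

By Lemmas~\ref{lgood} and \ref{lpairing}, every pair is good, and $\theta$
preserves all $6j$-symbols. This proves Theorem~\ref{thquantum}. Together with
Theorems~\ref{thdichotomy} and \ref{thcrystal}, it proves Theorem~\ref{thmain}.

\section{Applications and problems}

\subsection{Rigidity}

\begin{corollary}
For a categorification $\cC$, the following are equivalent:
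\begin{itemize}
\item[1.] $\cC$ is equivalent to some $\Rep_q^\phi$.
\item[2.] $\cC$ is rigid.
\item[3.] Some $V_\lambda$ with $\lambda\ne0$ has a left or right dual.
\item[4.] The $6j$-symbol $\kappa$ is non-zero at some node.
\end{itemize}
These conditions hold if $\cC$ has a braiding.
\end{corollary}
\begin{proof}
The implications $1\Rightarrow2\Rightarrow3$ are clear, and $4\Rightarrow1$
follows from Theorems~\ref{thdichotomy} and \ref{thquantum}. If 4 fails, then
$\cC$ is a twisted crystal category. A dual of $V_\lambda$ would have to be
$V_{\lambda^*}$, where $\lambda^*$ is the dual weight. One of its zigzag
identities would require a non-zero $6j$-symbol between the highest elements
$$v_\lambda\tensor v_{\lambda^*}^{\rm low}\tensor v_\lambda\quad\text{and}\quad
v_\lambda\tensor v_{\lambda^*}\tensor v_\lambda^{\rm low},$$
where $v^{\rm low}$ denotes a lowest element. These differ when $\lambda\ne0$, so
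3 fails.

If $\cC$ is braided, consider webs of depth $\alpha$ in $V^{\tensor3}$. The $k$th
elementary braiding acts on them by a linear combination of $1$ and $u_ku_k^*$.
By naturality, a product of the two braidings takes $u_1$ to a non-zero multiple
of $u_2$. This is impossible at a crystalline node, where both are diagonal.
\end{proof}

In particular, every rigid categorification admits a pivotal structure. The
corollary also applies to any cosemisimple Hopf algebra with the fusion rules of
$\mathfrak g$: its comodule category is some $\Rep_q^\phi$, with no hypothesis on
the antipode or on the dimensions of the comodules.

\subsection{Twists of crystals}

The scalar twists of $\Rep_q$ in Theorem~\ref{thmain} all come from $P/Q$. We
have not proved the analogous statement for crystals. There the theorem reduces
the classification to an abelian group, namely the cocycles in \eqref{ecrystal}
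modulo rescaling of the bases. It would be interesting to compute this group and
to decide whether it is larger than the image of $H^3(P/Q,\C^\times)$.

\subsection{Other fusion rules}

Our proof uses every fundamental weight and arbitrarily large levels. It does not
apply as it stands to groups that are not simply connected, or to the truncated
fusion rules at roots of unity. It is natural to ask for a classification without
rigidity in those cases as well.

\end{document}
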